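\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Pytlik--Szwarc theorem for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For every infinite hyperbolic group we construct a holomorphic family of uniformly bounded representations on a Hilbert space. Along a real segment, it joins a finite multiple of the regular representation to a representation containing the trivial one, with a common bound. This answers a question of Ozawa and proves the spectral conjecture of Boucher and \v{S}pakula in its strong form. It also shows that hyperbolic groups are $M_k$-weakly amenable for every $k,$ which answers a question of Vergara.
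\end{abstract}

\maketitle

\section{Introduction}

The model for this paper is a construction of Pytlik and Szwarc (\cite{PS}). Let $G$ be a free group of finite rank and let $\lambda$ be its regular representation on $l_2(G).$ Let $P$ be the operator which moves every vertex of the Cayley tree one step towards the identity $e$ and annihilates $\delta_e.$ Conjugating $\lambda$ by $1-zP$ and rescaling $\delta_e,$ they obtain representations $\pi_z,$ indexed by the open unit disk $\mathbb{D},$ such that
\begin{enumerate}
\item $\sup_g\|\pi_z(g)\|\leq C|1-z|/(1-|z|);$
\item $\pi_z(g)$ is holomorphic in $z,$ $\pi_0=\lambda,$ and the trivial representation splits off as $z\to1;$
\item $\langle\pi_z(g)\delta_e,\delta_e\rangle=z^{d(e,g)},$ where $d$ is the word metric;
\item $\pi_z(g)-\lambda(g)$ has finite rank.
\end{enumerate}

For real $z$ these representations are unitary. A hyperbolic group may have Kazhdan's property (T), and then no unitary family can approach the trivial representation in this way. For ${\rm Sp}(n,1),$ Cowling (\cite{Cow}) and Dooley (\cite{Do}) showed that uniformly bounded representations avoid this obstruction. Having proved that hyperbolic groups are weakly amenable, Ozawa asked in \cite{Oz} whether a family like those of \cite{Do,PS} can be constructed for them.

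Our main theorem provides such a family. Admissible metrics, strong hyperbolicity and the weak Schatten ideals $\mathcal{L}_{p,\infty}$ are defined in Section \ref{prelim}. Every word metric is admissible.

\begin{theorem}\label{main} Let $G$ be an infinite hyperbolic group with an admissible metric $d.$ There exist a finite multiple $(\lambda,H)$ of the regular representation, a unit vector $\xi\in H,$ a constant $C$ and representations $\pi_z,$ $z\in\mathbb{D},$ of $G$ on $H$ with the following properties.
\begin{enumerate}[{\rm (a)}]
\item\label{ma} For every $z\in\mathbb{D},$
$$\sup_{g\in G}\|\pi_z(g)\|\leq C\,\frac{|1-z|}{1-|z|}.$$
In particular, the representations $\pi_z,$ $0\leq z<1,$ have the common bound $C.$
\item\label{mb} We have $\pi_0=\lambda.$ For each $g,$ the operator $\pi_z(g)$ is a polynomial in $\sqrt{1-z}$ with coefficients in $\mathcal{L}(H).$ The limit representation $\pi_1$ fixes $\xi$ and leaves $\xi^{\perp}$ invariant.
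\item\label{mc} For $z\in\mathbb{D},$ all matrix coefficients of $\pi_z$ vanish at infinity. Moreover,
$$\langle\pi_z(g)\xi,\xi\rangle=\mathbf{E}\,z^{\tau_g},$$
where $\tau_g$ is an integer-valued random variable, not depending on $z,$ such that $C^{-1}d(e,g)\leq\tau_g\leq Cd(e,g).$
\item\label{md} There is $P\in\mathcal{L}(H)$ such that
$$\pi_z(g)-\lambda(g)-z[P,\lambda(g)]$$
has finite rank for all $z$ and $g.$ If $d$ is strongly hyperbolic with parameter $\varepsilon$ and balls of radius $t$ have $O(e^{p\varepsilon t})$ elements, $p>0,$ then $[P,\lambda(g)]\in\mathcal{L}_{p,\infty}.$
\end{enumerate}
\end{theorem}

Every non-elementary hyperbolic group has a metric as in \eqref{md}, and $p$ may be taken to be the Hausdorff dimension of the boundary in the associated visual metric. For a non-elementary convex cocompact Kleinian group, one may take the Hausdorff dimension of the limit set. Note that the coefficient in \eqref{mc} is an average of powers of $z,$ and not $z^{d(e,g)}$ itself.

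\begin{corollary}\label{cor} Let $G$ and $C$ be as in Theorem \ref{main}.
\begin{enumerate}[{\rm (i)}]
\item\label{ci} For every finite $K\subset G$ and $\epsilon>0,$ there exist a Hilbert space representation $\pi$ with $\sup_g\|\pi(g)\|\leq C$ and without non-zero invariant vectors, and a unit vector $\xi$ such that $\|\pi(g)\xi-\xi\|\leq\epsilon$ for $g\in K.$
\item\label{cii} The constant function $1$ is a pointwise limit of finitely supported functions of norm at most $1$ in the space $B_{2C}(G)$ of coefficients of representations bounded by $2C.$
\item\label{ciii} For every $k\geq2,$ the group $G$ is $M_k$-weakly amenable with constant at most $(2C)^k.$
\end{enumerate}
\end{corollary}

Assertion \eqref{ci} is the spectral conjecture of Boucher and \v{S}pakula (Conjecture 1 in \cite{BS}), in the stricter form described in the remark which follows it.\footnote{Its companion is Shalom's conjecture on proper cocycles, for which see \cite{Ni,GZ}. As pointed out in \cite{BS}, Schoenberg's passage from cocycles to families of representations is not available in the uniformly bounded setting. Cocycles are not discussed in this paper.} Among infinite groups with property (T), they record it as known only in the case of ${\rm Sp}(n,1).$ See also the questions at the end of \cite{V2}. Assertion \eqref{ciii} answers Question 1.9 in \cite{V3}. The case $k=2$ is Ozawa's theorem. For general $k,$ the property was known for groups acting properly on finite-dimensional CAT(0) cube complexes (\cite{V1}, see also \cite{GH}) and for simple Lie groups of rank one with finite centre (\cite{V3}).

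For general hyperbolic groups, the closest earlier results give up either the Hilbert space or the common bound. Boucher and \v{S}pakula approximate the trivial representation on subspaces of $L_q$ for large $q.$ Their Hilbert space representations reach it only when the boundary has dimension at most $2.$ The representations in Lafforgue's homotopy (\cite{La}) are allowed a small exponential growth. Juschenko and Nowak (\cite{JN}) approximate the trivial representation of any exact group by uniformly bounded ones, but without control of the bounds. For the relation between deformations of the regular representation and $L^2$-cohomology, see \cite{GT}.

The summability estimate in Theorem \ref{main} \eqref{md} follows a step in the proof of the trace theorem for quasi-Fuchsian groups by Connes, Sukochev and Zanin (\cite{CSZ}). There, equivariance shows that the variation of the Riemann mapping $Z$ on a tile decays exponentially with the displacement of the corresponding group element. Counting the orbit turns this into the estimate $[F,Z]\in\mathcal{L}_{p,\infty}$ for the quantized differential. The effect of a group element is then computed modulo a smaller ideal. Here the differential is $[P,\lambda(g)]$ and the counting argument is Lemma \ref{summability}; the finite rank operators play a role similar to that of the smaller ideal.

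Summability alone does not suffice, because $(1-zP)^{-1}$ need not be bounded. The new ingredient is the choice of $P.$ It is a Markov operator on the bounded subsets of $G$: a set grows at random, and only the part nearest to the base point is kept. For this choice, $P[P,\lambda(g)]$ has finite rank (Lemma \ref{key}), and nearby trajectories can be made to merge quickly (Lemma \ref{coupling}). The first fact makes each $\pi_z(g)$ bounded. The second gives the common bound.

Several other ideas are borrowed. The geometry behind Lemma \ref{key} is that of Cannon's cone types (\cite{Ca}). Averaging a flow towards a base point to gain exponential convergence is due to Mineyev (\cite{Mi}). Coalescence for first passage percolation on hyperbolic groups was proved by Basu and Mj (\cite{BM}). Our selection rule is used for branching processes in \cite{BDMM}, and the coupling method is Doeblin's. Writing $\pi_z$ through a change of base point follows Valette (\cite{Va}). Summability governed by the dimension of the boundary also appears in the work of Emerson and Nica (\cite{EN}).

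\section{Preliminaries}\label{prelim}

\subsection{General notation}

The letter $c$ stands for constants which depend only on $(G,d)$ and may change from line to line. Probability and expectation are denoted by $\mathbf{P}$ and $\mathbf{E}.$ We put $t_+=\max\{t,0\}$ and $0^0=1.$

For a countable set $S,$ the space of finitely supported functions on $S$ is $\mathbb{C}[S],$ with basis $\{\delta_A\}_{A\in S}.$ The matrix entries of an operator $T$ on $\mathbb{C}[S]$ are $T(D,A)=(T\delta_A)(D).$ We use the Schur test: if all rows and columns of $T$ have $l_1$-norm at most $M,$ then $\|T\|\leq M$ on $l_2(S).$

\subsection{The ideals $\mathcal{L}_{p,\infty}$}

Let $\mathcal{L}(H)$ be the algebra of bounded operators on $H.$ The compact operators whose $n$-th singular value is $O(n^{-1/p})$ form a two-sided ideal $\mathcal{L}_{p,\infty}$ in it. A bounded positive diagonal operator lies in $\mathcal{L}_{p,\infty}$ exactly when the number of its entries exceeding $s$ is $O(s^{-p})$ as $s\downarrow0.$

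\subsection{Metrics on hyperbolic groups}

\begin{definition} A left-invariant metric $d$ on $G$ is admissible if its balls are finite and there is $\delta>0$ with the following properties.
\begin{enumerate}[{\rm (a)}]
\item For any two pairs of points $(x,y)$ and $(u,v),$
\begin{equation}\label{four}
d(x,y)+d(u,v)\leq\max\{d(x,u)+d(y,v),\ d(x,v)+d(y,u)\}+\delta.
\end{equation}
\item Any $x$ and $y$ are joined by a rough geodesic. This is a family of points $w_t,$ $0\leq t\leq d(x,y),$ going from $x$ to $y,$ such that $\big|d(w_s,w_t)-|s-t|\big|\leq\delta.$
\end{enumerate}
It is strongly hyperbolic with parameter $\varepsilon>0$ if, in addition, for all $x,y,u,v,$
\begin{equation}\label{strong}
e^{\frac{\varepsilon}2(d(x,y)+d(u,v))}\leq e^{\frac{\varepsilon}2(d(x,u)+d(y,v))}+e^{\frac{\varepsilon}2(d(x,v)+d(y,u))}.
\end{equation}
\end{definition}

The following examples explain the hypothesis of Theorem \ref{main} \eqref{md} and are not used in the proofs. On a non-elementary hyperbolic group, the Green metric of a simple random walk is admissible and strongly hyperbolic (\cite{BHM,NS}). The growth condition then holds with $p$ equal to the Hausdorff dimension of the boundary in the visual metric of parameter $\varepsilon$ (\cite{Coo,BHM}). For a non-elementary convex cocompact Kleinian group, a free orbit in hyperbolic space gives such a metric with $\varepsilon=1$ (\cite{NS}). In that case the growth condition is Sullivan's orbit count, used in Lemma 3.1 of \cite{CSZ}.

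Multiplying $d$ by a constant affects neither Theorem \ref{main} nor the value of $p.$ \emph{From now on we assume that $\delta=1.$} We write $\mathbb{B}(x,t)$ for the closed ball and put
$$I_s(x,y)=\{v\in G:\ d(x,v)+d(v,y)\leq d(x,y)+s\}.$$
Whenever a base point called $o$ is under discussion, we set $|x|=d(o,x).$ The \emph{level} of a finite non-empty set $E$ is $|E|=d(o,E)=\min_{x\in E}|x|.$

\begin{lemma}\label{geometry} Let $o,u,a,b,v\in G.$
\begin{enumerate}[{\rm (i)}]
\item\label{gi} If $|v|+1<|b|-d(a,b),$ then $d(v,a)\leq d(v,b)+|a|-|b|+1.$
\item\label{gii} If $a,b\in I_s(o,u),$ then $d(a,b)\leq\big||a|-|b|\big|+s+1.$
\end{enumerate}
\end{lemma}
\begin{proof} For the pairs $(v,a)$ and $(b,o),$ inequality \eqref{four} reads
$$d(v,a)+|b|\leq\max\{d(v,b)+|a|,\ |v|+d(a,b)\}+1.$$
Under the assumption of \eqref{gi}, the maximum cannot be the second term. This proves \eqref{gi}. For \eqref{gii}, apply \eqref{four} to $(a,b)$ and $(o,u),$ and use $d(a,u)\leq|u|-|a|+s$ and $d(b,u)\leq|u|-|b|+s.$
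\end{proof}

\subsection{Spaces of coefficients}

We follow \cite{Pi,V1}. For $\kappa\geq1,$ the space $B_{\kappa}(G)$ consists of the functions $\varphi(g)=\langle\pi(g)\xi_1,\xi_2\rangle,$ where $\pi$ is a Hilbert space representation with $\sup_g\|\pi(g)\|\leq\kappa.$ The norm of $\varphi$ is the infimum of $\|\xi_1\|\|\xi_2\|$ over all such formulae. This is a Banach space which contains $\mathbb{C}[G],$ and $\|\varphi\|_{\infty}\leq\kappa\|\varphi\|_{B_{\kappa}}.$

A function $\varphi$ belongs to $M_k(G)$ if
$$\varphi(g_1\cdots g_k)=T_1(g_1)\cdots T_k(g_k),\quad g_1,\ldots,g_k\in G,$$
for some bounded maps $T_i:G\to\mathcal{L}(H_i,H_{i-1}),$ where the $H_i$ are Hilbert spaces and $H_0=H_k=\mathbb{C}.$ Its norm is the infimum of $\prod_i\sup_g\|T_i(g)\|.$ From the definitions,
\begin{equation}\label{mk}
\|\varphi\|_{M_k}\leq\kappa^k\|\varphi\|_{B_{\kappa}}.
\end{equation}
The group is $M_k$-weakly amenable with constant at most $\Lambda$ if $1$ is a pointwise limit of finitely supported functions whose $M_k$-norms do not exceed $\Lambda.$

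\section{Random growth with selection}\label{growth}

\subsection{States}

A \emph{state} is a non-empty subset of $G$ of diameter at most $30.$ The group acts on the set $S$ of states by left translations, with finitely many orbits and finite stabilisers. Hence the permutation representation on $l_2(S)$ is a direct summand of a finite multiple of the regular representation. On the complementary summand we shall leave the representation undeformed and put $P=0.$ It is therefore enough to prove Theorem \ref{main} with
$$H=l_2(S),\qquad\lambda(g)\delta_A=\delta_{gA},\qquad\xi=\delta_{\{e\}}.$$

\subsection{One step}

Let $\rho=(\rho_x)_{x\in G}$ be independent random radii, each equal to $100$ or $110$ with probability $\frac12.$ Let the threshold $r$ be independent of $\rho$ and uniformly distributed on $[11,12].$ For a finite non-empty $E\subset G$ and a base point $o,$ define growth and selection by
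$$\Gamma_{\rho}E=\bigcup_{x\in E}\mathbb{B}(x,\rho_x),\qquad\Sigma_{o,r}E=\{x\in E:\ |x|\leq|E|+r\}.$$
Consider the point with parameter $99$ on a rough geodesic going from a nearest point of $E$ to $o.$ It gives the upper bound in
\begin{equation}\label{speed}
|E|-110\leq|\Gamma_{\rho}E|\leq|E|-98,\quad\mbox{provided that }|E|\geq100.
\end{equation}
The lower bound is the triangle inequality. Since $\Sigma_{o,r}E$ contains the points of $E$ nearest to $o,$ we also have
\begin{equation}\label{sandwich}
\Sigma_{o,r}E\subset E'\subset E\quad\Longrightarrow\quad\Sigma_{o,r}E'=\Sigma_{o,r}E.
\end{equation}
A point $y$ of a state $A$ is called \emph{leading} if $|y|\leq|A|+9.$

\begin{lemma}\label{step} Let $A$ be a state with $|A|>200,$ and let $A'=\Sigma_{o,r}\Gamma_{\rho}A$ for some values of $\rho$ and $r.$
\begin{enumerate}[{\rm (i)}]
\item\label{si} The set $A'$ is a state.
\item\label{sii} If $A\subset I_s(o,u),$ then $A'\subset I_{s'}(o,u)$ with $s'=\max\{25,s-171\}.$
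\item\label{siii} Let $y$ be a leading point of $A.$ Suppose that $\rho_y=110$ and that $\rho_b=100$ for all other $b\in A.$ Then $A'=\Sigma_{o,r}\mathbb{B}(y,110).$ Moreover, every $y'\in G$ with $d(y,y')\leq110$ and $|y'|\leq|y|-101$ is a leading point of $A'.$
\end{enumerate}
\end{lemma}
\begin{proof} Let $x\in A'$ and choose $b\in A$ with $d(x,b)\leq\rho_b.$ By \eqref{speed},
\begin{equation}\label{drop}
|x|\leq|A|-86\leq|b|-86.
\end{equation}
Hence Lemma \ref{geometry} \eqref{gi} applies to $v=x$ and any $a\in A.$ It yields
\begin{equation}\label{reach}
d(x,a)\leq\rho_b+|a|-|A|+1,\quad a\in A.
\end{equation}

Take $a\in A$ with $|a|=|A|.$ By \eqref{reach}, $A'\subset\mathbb{B}(a,111).$ For $x,x'\in A',$ inequality \eqref{four} for the pairs $(x,x')$ and $(a,o)$ gives
$$d(x,x')+|A|\leq111+(|A|-86)+1.$$
Thus $d(x,x')\leq26,$ which proves \eqref{si}.

For the pairs $(x,u)$ and $(b,o),$ inequality \eqref{four} can be written as
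$$|x|+d(x,u)-|u|\leq\max\Big\{d(x,b)+|x|-|b|,\ 2(|x|-|b|)+|b|+d(b,u)-|u|\Big\}+1.$$
By \eqref{drop}, the right hand side is at most $\max\{24,s-172\}+1.$ This proves \eqref{sii}.

In the situation of \eqref{siii}, we have $d(x,y)\leq110.$ This is clear if $b=y,$ and follows from \eqref{reach} otherwise. So $A'\subset\mathbb{B}(y,110)\subset\Gamma_{\rho}A,$ and the first claim follows from \eqref{sandwich}. In particular, $|A'|\geq|y|-110.$ A point $y'$ as in the statement lies in $\mathbb{B}(y,110)$ and satisfies $|y'|\leq|A'|+9.$ It is therefore selected, and it is leading.
\end{proof}

\subsection{The operators $P_o$}

Define an operator on $\mathbb{C}[S]$ by
$$P_o\delta_A=
\begin{cases}
\mathbf{E}\,\delta_{\Sigma_{o,r}\Gamma_{\rho}A},&|A|>200,\\
\delta_{\{o\}},&|A|\leq200,\ A\neq\{o\},\\
0,&A=\{o\}.
\end{cases}$$
If $P_o(B,A)\neq0,$ then
\begin{equation}\label{range}
B\subset\mathbb{B}(u,230)\quad\mbox{for every }u\in A.
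\end{equation}
So every row and column of $P_o$ has at most $c$ non-zero entries, and $\|P_o\|\leq c.$ The construction is equivariant: $\lambda(g)P_o=P_{go}\lambda(g).$ We set $P=P_e,$ so that
\begin{equation}\label{commutator}
[P,\lambda(g)]=(P_e-P_g)\lambda(g).
\end{equation}

For $A\neq\{o\},$ the function $P_o\delta_A$ is a probability distribution on $S.$ These distributions define a Markov chain $A=A_0,A_1,\ldots,A_{\tau}=\{o\},$ which we call the \emph{trajectory} from $A$ towards $o.$ Each step except the last lowers the level by an amount between $98$ and $110.$ The last lowers it by at most $200.$ Thus no state is visited twice, and
\begin{equation}\label{time}
\frac{|A|}{200}\leq\tau\leq\frac{|A|}{98}+1.
\end{equation}
In particular, $1-zP_o$ is a bijection of $\mathbb{C}[S].$ Its inverse $R_o$ is given by
\begin{equation}\label{resolvent}
R_o\delta_A=\sum_{k\geq0}z^kP_o^k\delta_A=\mathbf{E}\sum_{k=0}^{\tau}z^k\delta_{A_k}.
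\end{equation}

\section{The commutator $[P,\lambda(g)]$}

\subsection{Summability}

The next proof follows the pattern of Theorem 1.1 (a) in \cite{CSZ}: an exponential bound at each point of the orbit, followed by a count of the orbit. It is the only place where the threshold $r$ needs to be random.

\begin{lemma}\label{summability} Suppose that \eqref{strong} holds and that ${\rm Card}(\mathbb{B}(e,t))=O(e^{p\varepsilon t}).$ Then $[P,\lambda(g)]\in\mathcal{L}_{p,\infty}$ for every $g\in G.$
\end{lemma}
\begin{proof} Take $o=e,$ and let $c_g$ denote constants which may also depend on $g.$ Let $A$ be a state at distance greater than $200$ from both $e$ and $g,$ and let $E=\Gamma_{\rho}A.$ For $x,y\in E,$ put
$$\alpha=d(e,x)+d(g,y),\qquad\beta=d(e,y)+d(g,x).$$
Both numbers are at least $2|A|-220-d(e,g).$ Since $d(x,y)\leq250,$ two applications of \eqref{strong} give $|e^{\varepsilon\alpha/2}-e^{\varepsilon\beta/2}|\leq c_g.$ By the mean value theorem, $|\alpha-\beta|\leq c_ge^{-\varepsilon|A|}.$

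This bounds the oscillation of $d(e,\cdot)-d(g,\cdot)$ on $E.$ Hence, for every $x\in E,$ the numbers
$$d(e,x)-d(e,E)\quad\mbox{and}\quad d(g,x)-d(g,E)$$
differ by at most $c_ge^{-\varepsilon|A|}.$ The sets $\Sigma_{e,r}E$ and $\Sigma_{g,r}E$ coincide unless $r$ falls between these numbers for some $x\in E.$ Since ${\rm Card}(E)\leq c,$ we obtain
$$\|(P_e-P_g)\delta_A\|_1\leq c_ge^{-\varepsilon|A|}.$$
Only finitely many states were excluded, so this holds for all $A$ after increasing $c_g.$

Let $M$ be the diagonal operator with entries $e^{-\varepsilon|A|}.$ We have shown that $P_e-P_g=TM,$ where $T$ has bounded entries. Each row and column of $T$ has at most $c$ non-zero entries, so $T$ is bounded. The number of states with $|A|\leq t$ is $O(e^{p\varepsilon t}),$ which means that $M\in\mathcal{L}_{p,\infty}.$ It remains to use \eqref{commutator}.
\end{proof}

\subsection{The key identity}

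We call a state \emph{far} from the pair $(o,o')$ if it is disjoint from $I_{1000}(o,o'),$ and \emph{near} otherwise. This notion is symmetric in $o$ and $o'.$ For a given pair, only finitely many states are near. A far state is at distance greater than $500$ from both $o$ and $o'.$

\begin{lemma}\label{key} If $A$ is far from $(o,o'),$ then $P_{o'}P_o\delta_A=P_{o'}^2\delta_A.$
\end{lemma}
\begin{proof} Let $(\rho,r)$ and $(\rho',r')$ be the random data of the two steps. Put $E=\Gamma_{\rho}A$ and $A'=\Sigma_{o,r}E.$ We claim that, for all values of the data,
\begin{equation}\label{invisible}
\Sigma_{o',r'}\Gamma_{\rho'}A'=\Sigma_{o',r'}\Gamma_{\rho'}E.
\end{equation}
Since $d(o,A)>200$ and $d(o',A')>200,$ the left hand side has distribution $P_{o'}P_o\delta_A.$ The right hand side does not involve $o.$ As $A$ is also far from $(o',o'),$ the lemma follows by applying \eqref{invisible} to both pairs.

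By \eqref{sandwich}, it suffices to show that each $v\in\Sigma_{o',r'}\Gamma_{\rho'}E$ lies in $\Gamma_{\rho'}A'.$ Take $a\in A$ with $|a|=|A|.$ We have $d(a,v)\leq250,$ and two applications of \eqref{speed} with base point $o'$ give $d(v,o')\leq d(a,o')-184.$ Inequality \eqref{four} for the pairs $(v,o)$ and $(a,o')$ reads
$$|v|+d(a,o')\leq\max\{d(v,a)+d(o,o'),\ d(v,o')+|a|\}+1.$$
Since $A$ is far, $d(o,o')<|a|+d(a,o')-1000.$ Therefore,
\begin{equation}\label{vlevel}
|v|\leq|a|-183.
\end{equation}

Choose $y\in E$ with $d(v,y)\leq\rho'_y.$ If $y\in A',$ we are done. Otherwise, take $x\in E$ with $|x|=|E|.$ Then $x\in A'$ and $|y|>|x|+11.$ Both $x$ and $y$ lie in $\mathbb{B}(a,140),$ so \eqref{four} for the pairs $(x,y)$ and $(a,o)$ gives
$$d(x,y)+|a|\leq140+|y|+1.$$
Together with \eqref{vlevel}, this shows that $|y|-d(x,y)\geq|a|-141>|v|+1.$ By Lemma \ref{geometry} \eqref{gi},
$$d(v,x)\leq d(v,y)+|x|-|y|+1\leq110-11+1=100\leq\rho'_x.$$
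Hence $v\in\Gamma_{\rho'}A',$ as required.
\end{proof}

\section{Proof of Theorem \ref{main} \eqref{ma}}

\subsection{Merging two trajectories}

\begin{lemma}\label{coupling} There is $\theta\in(0,1),$ depending only on $(G,d),$ with the following property. Let $o,u\in G$ and let $A,B\subset\mathbb{B}(u,300)$ be states. The trajectories $(A_k)_{k\leq\tau}$ and $(B_k)_{k\leq\tau'}$ towards $o$ can be realised on one probability space, together with random times $\sigma\leq\tau$ and $\sigma'\leq\tau',$ so that
$$(A_{\sigma},\ldots,A_{\tau})=(B_{\sigma'},\ldots,B_{\tau'})$$
and so that $J=\max\{\sigma,\sigma'\}$ satisfies $\mathbf{P}(J\geq j)\leq c\theta^j$ for all $j.$
\end{lemma}
\begin{proof} Fix a rough geodesic $(w_t)_{0\leq t\leq|u|}$ from $o$ to $u,$ and put $t_i=|u|-3250i.$ For $i\geq1$ with $t_i\geq200,$ define the $i$-th \emph{checkpoint} $X_i$ of a trajectory to be its first state of level at most $t_i.$ Then
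$$t_i-110<|X_i|\leq t_i.$$
Both trajectories start inside $I_{600}(o,u),$ and they need more than four steps to reach a checkpoint. By Lemma \ref{step} \eqref{sii}, $X_i\subset I_{25}(o,u).$

{\bf Step 1:} Let $i\geq1$ and $t_{i+1}\geq200.$ Put $s=t_{i+1}+50,$ and let $\nu_i$ be the distribution of $\Sigma_{o,r}\mathbb{B}(w_s,110).$ We show that, for every value of $X_i,$ the conditional distribution of $X_{i+1}$ is at least $\eta\nu_i,$ where
$$\eta=2^{-31\,{\rm Card}(\mathbb{B}(e,30))}.$$

Let $t=|X_i|$ and $\ell=(t-s)/30.$ Since $3090<t-s\leq3200,$ we have $103<\ell<107.$ Choose $y_0\in X_i$ with $|y_0|=t,$ and put $y_k=w_{t-k\ell}$ for $1\leq k\leq30.$ Thus $y_{30}=w_s.$ We claim that
\begin{equation}\label{steer}
d(y_k,y_{k+1})\leq110,\qquad|y_{k+1}|\leq|y_k|-101,\qquad0\leq k<30.
\end{equation}
All these inequalities follow from the definition of a rough geodesic, except the bound on $d(y_0,y_1).$ For that one, note that
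$$d(y_0,u)\leq|u|-t+25,\qquad d(y_1,u)\leq|u|-t+\ell+1,\qquad|y_1|\leq t-\ell+1.$$
Inequality \eqref{four} for the pairs $(y_0,y_1)$ and $(o,u)$ now gives
$$d(y_0,y_1)\leq\max\{\ell+1,\ 26-\ell\}+1<110.$$

Number the steps following $X_i$ by $k=0,1,\ldots$ Consider the event that, for each $0\leq k\leq30,$ the radii used in step $k$ equal $110$ at $y_k$ and $100$ on the rest of $\mathbb{B}(y_k,30).$ This event has probability $\eta$ and is independent of the thresholds. Suppose that it occurs. By \eqref{steer} and Lemma \ref{step} \eqref{siii}, induction shows that $y_k$ is a leading point of the state from which step $k$ is made. Each of these states has level at least $s-10>t_{i+1}\geq200,$ so the lemma does apply. Step $30$ produces the state $\Sigma_{o,r}\mathbb{B}(w_s,110),$ whose level is at most $s-97<t_{i+1}.$ This state is therefore $X_{i+1},$ and Step 1 is complete.

{\bf Step 2:} Run the two trajectories independently up to their first checkpoints. Suppose that their $i$-th checkpoints differ and that $t_{i+1}\geq200.$ By Step 1, we can sample the next two checkpoints with the correct marginals so that they coincide with probability at least $\eta.$ We then sample the two connecting pieces from their conditional distributions. As soon as two checkpoints coincide, we let the trajectories continue together, and we let $\sigma,\sigma'$ be the times of arrival at this common state. If this never happens, or if there are no checkpoints, we complete the trajectories independently and put $\sigma=\tau,$ $\sigma'=\tau'.$

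Let $i\geq1.$ If $t_i\geq200,$ each trajectory reaches its $i$-th checkpoint within $40i$ steps, and the probability that they have not merged there is at most $(1-\eta)^{i-1}.$ If $t_i<200,$ then $\tau,\tau'\leq40i$ by \eqref{time}. In both cases $\mathbf{P}(J>40i)\leq(1-\eta)^{i-1}.$ We may take $\theta=(1-\eta)^{1/40}.$
\end{proof}

\subsection{Estimates for $R_o$}

Fix $z\in\mathbb{D}$ and put
$$b_n=\sum_{j\geq1}j\theta^j|z|^{(n-2-j)_+},\quad n\geq0.$$
Since $\sum_{n\geq0}|z|^{(n-2-j)_+}=j+2+(1-|z|)^{-1},$ we have
\begin{equation}\label{bn}
\sup_nb_n\leq c,\qquad\sum_nb_n\leq\frac{c}{1-|z|},\qquad\sum_nb_n^2\leq\frac{c}{1-|z|}.
\end{equation}
For a state $A,$ let $m(A)$ be the integer part of $|A|/200.$

\begin{lemma}\label{green} Let $A,B,D$ be states, let $u\in A,$ and suppose that $B\subset\mathbb{B}(u,300).$ The functions $R_o\delta_A$ and $R_o\delta_B$ vanish at $D$ unless $D\subset I_{600}(o,u).$ With $n=|m(A)-m(D)|,$ we have
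$$|R_o(D,A)|\leq cb_n,\qquad|R_o(D,A)-R_o(D,B)|\leq c\big(\theta^n+|1-z|b_n\big).$$
If $D=\{o\},$ the term $\theta^n$ may be omitted.
\end{lemma}
\begin{proof} The claim about supports follows from \eqref{resolvent} and Lemma \ref{step} \eqref{sii}.

We have $|m(A)-m(B)|\leq2,$ and $m$ changes by at most $1$ in each step. So neither trajectory can visit $D$ before time $n-2,$ and each visits it at most once. In particular, $|R_o(D,A)|\leq|z|^{(n-2)_+}\leq\theta^{-1}b_n.$

Using the coupling of Lemma \ref{coupling} in \eqref{resolvent}, we write
$$R_o(\delta_A-\delta_B)=\mathbf{E}\Big(\sum_{k<\sigma}z^k\delta_{A_k}-\sum_{k<\sigma'}z^k\delta_{B_k}\Big)+\mathbf{E}\Big((z^{\sigma}-z^{\sigma'})\sum_{k=0}^{\tau-\sigma}z^k\delta_{A_{\sigma+k}}\Big).$$
At $D,$ the first term has modulus at most $2\mathbf{P}(J>n-2)\leq c\theta^n.$ It vanishes at $\{o\},$ because $\sigma\leq\tau$ and $\sigma'\leq\tau'.$ In the second term we have $|z^{\sigma}-z^{\sigma'}|\leq J|1-z|,$ and $A_{\sigma+k}=D$ forces $k\geq(n-2-J)_+.$ Its modulus at $D$ is thus at most
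$$|1-z|\,\mathbf{E}\big(J|z|^{(n-2-J)_+}\big)\leq c|1-z|b_n.\qedhere$$
\end{proof}

\subsection{Change of base point}

Let $\zeta=\sqrt{1-z}$ (the principal branch), and let $Q_o$ be the orthogonal projection onto $\mathbb{C}\delta_{\{o\}}.$ The operator
$$W_o=(1-zP_o)(1-Q_o+\zeta Q_o)$$
is a bijection of $\mathbb{C}[S],$ with inverse $(1-Q_o+\zeta^{-1}Q_o)R_o.$ We put
$$V_{o,o'}=W_o^{-1}W_{o'}.$$

\begin{lemma}\label{change} For all $o,o'\in G$ and $z\in\mathbb{D},$ we have
$$\|V_{o,o'}\|\leq c\,\frac{|1-z|}{1-|z|}.$$
\end{lemma}
\begin{proof} Write $V=V_{o,o'}.$ We estimate its far and near columns separately.

{\bf Step 1:} Let $A$ be far, and put $f=\delta_A+z(P_o-P_{o'})\delta_A.$ By \eqref{range}, $f$ vanishes at $\{o\}.$ By Lemma \ref{key}, with $o$ and $o'$ interchanged,
$$W_of=(1-zP_o)f=\delta_A-zP_{o'}\delta_A-z^2P_o(P_o-P_{o'})\delta_A=W_{o'}\delta_A.$$
In other words,
\begin{equation}\label{far}
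V\delta_A=\delta_A+z(P_o-P_{o'})\delta_A\quad\mbox{for every far }A.
\end{equation}
Hence the far columns form an operator of norm at most $c.$

{\bf Step 2:} Let $A$ be near, and choose $u\in A\cap I_{1000}(o,o').$ We have $W_{o'}\delta_{\{o'\}}=\zeta\delta_{\{o'\}},$ while for $A\neq\{o'\}$
$$W_{o'}\delta_A=(1-z)\delta_A+z\sum_BP_{o'}(B,A)(\delta_A-\delta_B).$$
The last sum is a convex combination. By \eqref{range}, Lemma \ref{green} applies to each of its terms. With $n=|m(A)-m(D)|,$ we obtain
\begin{equation}\label{entries}
|V(D,A)|\leq
\begin{cases}
c(\theta^n+|1-z|b_n),&D\neq\{o\},\ A\neq\{o'\},\\
c|\zeta|b_n,&D=\{o\},\ A\neq\{o'\},\\
c|\zeta|b_n,&D\neq\{o\},\ A=\{o'\}.
\end{cases}
\end{equation}
The remaining entry is
\begin{equation}\label{corner}
V(\{o\},\{o'\})=\mathbf{E}\,z^{\tau},
\end{equation}
where $\tau$ is the length of the trajectory from $\{o'\}$ towards $o.$

The triangle inequality gives $I_{600}(o,u)\subset I_{1600}(o,o').$ So the non-zero entries of the near columns have both indices in the set $S_0$ of states which meet $I_{1600}(o,o').$ Two states of $S_0$ with the same value of $m$ contain points of $I_{1600}(o,o')$ whose distances from $o$ differ by at most $230.$ By Lemma \ref{geometry} \eqref{gii}, these points are at distance at most $1831$ from each other. Thus $m$ takes each value at most $c$ times on $S_0.$

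Put $q=|1-z|/(1-|z|),$ and note that $q\geq1.$ By the Schur test and \eqref{bn}, the entries in the first line of \eqref{entries} form an operator of norm at most
$$c\sum_{n\geq0}\big(\theta^n+|1-z|b_n\big)\leq cq.$$
The second line describes a single row and the third a single column. Each of them has $l_2$-norm at most
$$c|\zeta|\Big(\sum_{n\geq0}b_n^2\Big)^{\frac12}\leq cq^{\frac12}.$$
The entry \eqref{corner} has modulus at most $1.$ Adding these bounds to that of Step 1 proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \eqref{ma}] Define a representation of $G$ on $\mathbb{C}[S]$ by
$$\pi_z(g)=W_e^{-1}\lambda(g)W_e.$$
By equivariance, $\lambda(g)W_e=W_g\lambda(g).$ Therefore,
\begin{equation}\label{piz}
\pi_z(g)=V_{e,g}\lambda(g).
\end{equation}
By Lemma \ref{change}, $\pi_z$ extends to a representation on $l_2(S)$ with the required bound.
\end{proof}

\section{Proof of Theorem \ref{main} \eqref{mb}, \eqref{mc} and \eqref{md}}

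In this section $o=e,$ and the words far and near refer to the pair $(e,g).$

\begin{proof}[Proof of Theorem \ref{main} \eqref{mb}] For $z=0$ we have $W_e=1,$ so $\pi_0=\lambda.$

Fix $g.$ By \eqref{far}, the far columns of $V_{e,g}$ form an operator which is an affine function of $z=1-\zeta^2.$ The near columns form a finite matrix whose entries are polynomials in $\zeta$ and $\zeta^{-1}.$ By Lemma \ref{change}, these entries are bounded for $0<\zeta\leq1,$ so no negative powers occur. Hence $\pi_z(g)$ is a polynomial in $\zeta.$ Its value $\pi_1(g)$ at $\zeta=0$ is a norm limit, so $\pi_1$ is a representation.

Let $z\uparrow1$ in \eqref{far}, \eqref{entries} and \eqref{corner}. In the limit, the row $\{e\}$ and the column $\{g\}$ of $V_{e,g}$ vanish, except for their common entry, which equals $1.$ By \eqref{piz}, this means that $\pi_1(g)\xi=\xi$ and $\pi_1(g)^*\xi=\xi.$
\end{proof}

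\begin{proof}[Proof of Theorem \ref{main} \eqref{mc}] Let $\tau_g$ be the length of the trajectory from $\{g\}$ towards $e.$ By \eqref{piz} and \eqref{corner}, we have $\langle\pi_z(g)\xi,\xi\rangle=\mathbf{E}\,z^{\tau_g}.$ The bounds on $\tau_g$ follow from \eqref{time}, since $\tau_e=0$ and $d(e,g)$ is bounded away from zero for $g\neq e.$

Fix $z\in\mathbb{D}$ and states $A,D.$ The vector $W_e\delta_A$ is a finite linear combination of vectors $\delta_B.$ For each of them, \eqref{resolvent} gives
$$|R_e(D,gB)|\leq|z|^{(m(gB)-m(D))_+}\to0,\quad g\to\infty.$$
Hence $\langle\pi_z(g)\delta_A,\delta_D\rangle\to0.$ Since $\pi_z$ is uniformly bounded and $\mathbb{C}[S]$ is dense, the same holds for every coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \eqref{md}] Only finitely many states are near. By \eqref{far}, the operator $V_{e,g}-1-z(P_e-P_g)$ has finite rank. Multiplying it on the right by $\lambda(g)$ and using \eqref{commutator} and \eqref{piz}, we obtain the first assertion. The second is Lemma \ref{summability}.
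\end{proof}

\section{Proof of Corollary \ref{cor}}

Put $\varphi_z(g)=\langle\pi_z(g)\xi,\xi\rangle.$ The analytic continuation argument below is the one customarily used to deduce weak amenability from a holomorphic family (see, e.g., \cite{GH,V1}).

\begin{lemma}\label{closure} For $0\leq z<1,$ the function $\varphi_z$ lies in the closure of $\mathbb{C}[G]$ in $B_{2C}(G).$
\end{lemma}
\begin{proof} The set $\Omega=\{z:\ |1-z|<2(1-|z|)\}$ is an open convex subset of $\mathbb{D}$ which contains $[0,1).$ For $z\in\Omega,$ the representation $\pi_z$ is bounded by $2C.$

Suppose that the closed disk with centre $z_0$ and radius $s$ lies in $\Omega,$ and put $z(\alpha)=z_0+se^{2\pi i\alpha}.$ The $n$-th Taylor coefficient of $\varphi_z(g)$ at $z_0$ equals
$$s^{-n}\int_0^1\langle\pi_{z(\alpha)}(g)\xi,\xi\rangle e^{-2\pi in\alpha}d\alpha.$$
As a function of $g,$ it is a coefficient of the direct integral of the representations $\pi_{z(\alpha)}$ on $L_2([0,1],H).$ Its norm in $B_{2C}(G)$ is at most $s^{-n}.$ It follows that $z\mapsto\varphi_z$ is a holomorphic map from $\Omega$ to $B_{2C}(G).$

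At $z_0=0,$ the Taylor coefficients are the functions $g\mapsto\mathbf{P}(\tau_g=n).$ They are finitely supported by Theorem \ref{main} \eqref{mc}. So the image of $\varphi_z$ in the quotient of $B_{2C}(G)$ by the closure of $\mathbb{C}[G]$ vanishes for $z$ near $0.$ By the identity theorem, it vanishes on all of $\Omega.$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}] For $0\leq z<1,$ the representation $\pi_z$ is bounded by $C.$ It has no non-zero invariant vectors, because $G$ is infinite and all coefficients vanish at infinity. By Theorem \ref{main} \eqref{mb}, $\pi_z(g)\xi\to\xi$ as $z\uparrow1$ for each $g.$ This proves \eqref{ci}.

The functions $\varphi_{1-1/n}$ have norm at most $1$ in $B_{2C}(G)$ and tend to $1$ pointwise. By Lemma \ref{closure}, there are $\psi_n\in\mathbb{C}[G]$ with $\|\psi_n-\varphi_{1-1/n}\|_{B_{2C}}\leq1/n.$ The functions $\frac{n}{n+1}\psi_n$ satisfy \eqref{cii}. Assertion \eqref{ciii} follows from \eqref{cii} and \eqref{mk}.
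\end{proof}

\begin{remark}{\rm The direct sum of the representations $\pi_{1-1/n}$ is bounded by $C,$ has almost invariant vectors, and has coefficients vanishing at infinity. The existence of a unitary representation with the last two properties is the Haagerup property. In particular, the common bound in Theorem \ref{main} \eqref{ma} cannot be $1$ when $G$ has property (T).}
\end{remark}

\end{document}
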